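\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[utf8]{inputenc}

\newcommand{\multialg}[1]{\mathcal{M}(#1)}
\newcommand{\corona}[1]{\mathcal{Q}(#1)}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fN}{\mathfrak N}
\newcommand{\K}{\mathbb K}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Coronas of simple nuclear $C^\ast$-algebras]{Every unital $C^\ast$-algebra is the corona of a simple nuclear $C^\ast$-algebra}
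\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sakai asked in 1971 whether every unital $C^\ast$-algebra is the corona algebra of a simple $C^\ast$-algebra. We show that the answer is yes, and that the simple algebra can be chosen nuclear and purely infinite. If the prescribed corona is separable, it can instead be chosen AF. The proofs use no axioms beyond ZFC. We also show that the corrected Elliott--Kucerovsky theorem and the corona factorisation property both fail for a stable, simple AF algebra which is not $\sigma$-unital.
\end{abstract}

\maketitle

\section{Introduction and an example}

An extension $0\to\fB\to\fE\to\fA\to0$ of $C^\ast$-algebras is determined by its Busby map, a $\ast$-homomorphism from $\fA$ to the \emph{corona algebra} $\corona{\fB}=\multialg{\fB}/\fB$. To understand the extensions by $\fB$ is therefore to understand $\corona{\fB}$. For separable algebras with $\fB$ stable, Elliott and Kucerovsky \cite{EK} identified the unital extensions which absorb all unital, trivial, weakly nuclear ones. They are the \emph{purely large} extensions, i.e.~those for which $\overline{x\fB x^\ast}$ contains a $\sigma$-unital, stable $C^\ast$-subalgebra full in $\fB$ whenever $x\in\fE\setminus\fB$. Gabe \cite{Gabe} proved that in the non-unital case one must also ask that the zero extension is absorbed, and he noted that $\fB$ need only be $\sigma$-unital.

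A stable $C^\ast$-algebra has the \emph{corona factorisation property} if its full multiplier projections are properly infinite. For $\sigma$-unital algebras this follows from finite nuclear dimension \cite{Robert}, and it implies that full extensions are purely large \cite{KN}. In a similar vein, Farah and Szab\'o \cite{FS} showed that absorption of a strongly self-absorbing algebra passes, in a strong local form, from a $\sigma$-unital algebra to its corona. In all of these results, regularity of $\fB$ forces regularity of $\corona{\fB}$.

Without a countability assumption, even the question of which algebras are coronas has been open. Sakai \cite[Problems 5--7]{Sakai3} asked whether every unital $C^\ast$-algebra, or at least every abelian one, is the corona of a simple $C^\ast$-algebra. He realised the finite-dimensional ones, by non-separable simple algebras coming from von Neumann factors. The problem is recorded as open in \cite{FV} and in the survey \cite{FGVV}. If simplicity is dropped, the answer is known to be positive \cite[Proposition 3.2]{FV}. Ghasemi and Koszmider \cite{GK} have also constructed a non-simple extension of compact operators by compact operators with one-dimensional corona.

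We solve Sakai's problem, and we do so with algebras which are locally as regular as possible. Theorem \ref{t:nuclear} says that \emph{every unital $C^\ast$-algebra is the corona of a simple, nuclear, purely infinite $C^\ast$-algebra}. Theorem \ref{t:AF} says that \emph{every separable, unital $C^\ast$-algebra is the corona of a simple AF algebra}. Thus $C([0,1])$ and the non-exact algebra $C^\ast(\mathbb F_2)$ are coronas of simple AF algebras. In Section 4 we deduce that $\sigma$-unitality cannot be removed from the results of \cite{Gabe} and \cite{Robert} quoted above, even for stable, simple AF ideals.

Our algebras are not separable. This is unavoidable, since a $\sigma$-unital, non-unital $C^\ast$-algebra has a non-separable corona. For separable coronas we attain the least possible density, $\aleph_1$. We do not know whether the AF theorem extends to non-separable coronas.

The method is a noncommutative version of the proof that the deleted Tychonoff plank has only one compactification. Reflection along a closed unbounded set is a standard tool for non-separable $C^\ast$-algebras, see e.g.~\cite{FK}. To obtain simplicity we borrow a construction of Kumjian \cite{Kumjian} and the point evaluations of Goodearl \cite{Goodearl}. The new ingredient is the notion of a sealed inclusion (Definition \ref{d:sealed}).

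Throughout, $\fD$ is a non-zero, unital $C^\ast$-algebra, and tensor products are minimal. The \emph{density} of a $C^\ast$-algebra is the least cardinality of a dense subset. If $a$ is an element of a unital $C^\ast$-algebra, then $\hat a$ is the function $\varphi\mapsto\varphi(a)$ on the state space. A \emph{conditional expectation} onto a $C^\ast$-subalgebra is a contractive, completely positive projection onto it. It is automatically a bimodule map.

We begin with the familiar non-simple example.

\begin{example}\label{e:omega1}
Let $\fB=C_0(\omega_1,\fD)$, where $\omega_1$ has the order topology. Then $\multialg{\fB}=C_b(\omega_1,\fD)$. A continuous function from $\omega_1$ to a metric space is eventually constant, so $\corona{\fB}\cong\fD$.
\end{example}

In this example every separable subalgebra of $\fB$ has a unit in $\fB$. No construction with that feature can give the results we want.

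\begin{lemma}\label{l:obstruction}
Let $\fB$ be exact. Suppose that for every separable $C^\ast$-subalgebra $\fB_0\subset\fB$ there is a self-adjoint $t\in\fB$ with $tb=b$ for all $b\in\fB_0$. Then $\multialg{\fB}$ and $\corona{\fB}$ are exact.
\end{lemma}
\begin{proof}
Let $\fA\subset\multialg{\fB}$ be a separable $C^\ast$-subalgebra. Choose a separable, $\fA$-invariant $C^\ast$-subalgebra $\fB_0\subset\fB$ on which $\fA$ acts isometrically, and choose $t$ for $\fB_0$. The idealiser of $\fB_0$ in $\fB$ maps to $\multialg{\fB_0}$, and this map sends $tat$ to $a$ for $a\in\fA$. Hence $\fA$ embeds in a quotient of a subalgebra of $\fB$. The lemma follows since exactness passes to subalgebras, quotients and increasing unions \cite{BO}.
\end{proof}

So rather than adjoining a unit for each stage of the construction, we will adjoin a projection which only sees the states of that stage.

\section{Controlling the multipliers}

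We first set up inclusions along which $\fD$ keeps acting.

\begin{definition}
A \emph{$\fD$-algebra} is a $C^\ast$-algebra $\fB$ with a unital $\ast$-homomorphism $\rho\colon\fD\to\multialg{\fB}$. We write $db$ for $\rho(d)b$. It is \emph{essential} if the induced map $\fD\to\corona{\fB}$ is injective. In that case we write $\fB+\fD$ for the unital $C^\ast$-subalgebra $\fB+\rho(\fD)$ of $\multialg{\fB}$. Each of its elements is uniquely of the form $b+d$.

An inclusion $\fB\subset\fC$ of $\fD$-algebras is \emph{admissible} if the two actions of $\fD$ agree on $\fB$, and there is a conditional expectation of $\fC$ onto $\fB$.

A \emph{chain} is an increasing family $(\fB_\xi)_{\xi<\lambda}$ of $\fD$-algebras with compatible actions, indexed by a limit ordinal, such that each $\fB_\xi\subset\fB_{\xi+1}$ is admissible, and $\fB_\delta=\overline{\bigcup_{\xi<\delta}\fB_\xi}$ for each limit ordinal $\delta<\lambda$.
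\end{definition}

Admissible inclusions clearly compose.

\begin{lemma}\label{l:basic}
\begin{itemize}
\item[$(i)$] If $\fB\subset\fC$ is admissible and $\fB$ is essential, then $\fC$ is essential.
\item[$(ii)$] The inductive limit $\fB$ of a chain $(\fB_\xi)_{\xi<\lambda}$ is a $\fD$-algebra, and each $\fB_\xi\subset\fB$ is admissible.
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$: Let $\Phi\colon\fC\to\fB$ be a conditional expectation, and suppose that $d\in\fD$ acts on $\fC$ as an element $c\in\fC$. For $b\in\fB$ we get $db=\Phi(db)=\Phi(cb)=\Phi(c)b$. So $d$ acts on $\fB$ as an element of $\fB$, and hence $d=0$.

$(ii)$: The actions are compatible and contractive, so they extend to $\fB$. Fix $\xi$. We define conditional expectations $\Phi_\eta\colon\fB_\eta\to\fB_\xi$ for $\eta\geq\xi$ by recursion, starting from $\Phi_\xi=\id$. Let $\Phi_{\eta+1}$ be $\Phi_\eta$ composed with an expectation $\fB_{\eta+1}\to\fB_\eta$. This extends $\Phi_\eta$. At limit ordinals, and finally at $\lambda$, extend by continuity.
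\end{proof}

In the situation of $(i)$, the map $b+d\mapsto b+d$ is a unital embedding of $\fB+\fD$ in $\multialg{\fC}$, and we will treat it as an inclusion.

\begin{definition}\label{d:sealed}
Let $\fB$ be an essential $\fD$-algebra, and let $S$ be the state space of $\fB+\fD$. An admissible inclusion $\fB\subset\fC$ is \emph{sealed} if there are a projection $t\in\fC$ and a unital, completely positive map $\Psi\colon t\fC t\to C(S)$ such that
\[
\Psi(tat)=\hat a\qquad\text{for all }a\in\fB+\fD.
\]
\end{definition}

If $\fB\subset\fC$ is sealed and $\fC\subset\fC'$ is admissible, then $\fB\subset\fC'$ is sealed. Indeed, an expectation $\fC'\to\fC$ maps $t\fC't$ unitally to $t\fC t$, and we may compose it with $\Psi$.

\begin{proposition}\label{p:sealed}
Let $\fB\subset\fC$ be sealed, and let $m\in\multialg{\fC}$ satisfy $m\fB\subset\fB$ and $\fB m\subset\fB$. Then there is a unique $a\in\fB+\fD$ such that $mb=ab$ for all $b\in\fB$.
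\end{proposition}
\begin{proof}
Uniqueness holds because $\fB+\fD\subset\multialg{\fB}$. Let $S_0\subset S$ be the convex set of states whose restriction to $\fB$ has norm one. The states of $\fB$ detect the top of the spectrum of any self-adjoint multiplier of $\fB$. So $S_0$ is dense in $S$ by the Hahn--Banach theorem.

Let $f=\Psi(tmt)\in C(S)$, and let $(e_i)$ be an approximate unit of $\fB$. For $\varphi\in S_0$, the formula $\theta(x)=\Psi(txt)(\varphi)$ defines a state on $\multialg{\fC}$ which agrees with $\varphi$ on $\fB+\fD$. By the Cauchy--Schwarz inequality,
\[
|\theta(m(1-e_i))|^2\leq\|m\|^2\,\varphi(1-e_i)\longrightarrow0.
\]
Since $me_i\in\fB$, it follows that
\begin{equation}\label{eq:affine}
f(\varphi)=\lim_i\varphi(me_i)\qquad\text{for all }\varphi\in S_0.
\end{equation}
Thus $f$ is affine on $S_0$. As $f$ is continuous and $S_0$ is dense, $f$ is affine on $S$. By Kadison's function representation, $f=\hat a$ for some $a\in\fB+\fD$.

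Now \eqref{eq:affine} says that the multiplier of $\fB$ defined by $m-a$ is annihilated by the canonical extension of every state of $\fB$. These extensions separate the points of $\multialg{\fB}$, so $(m-a)\fB=0$.
\end{proof}

In a long chain, every multiplier leaves many of the terms invariant. This gives the following.

\begin{theorem}\label{t:chain}
Let $\lambda$ be an uncountable regular cardinal, and let $(\fB_\xi)_{\xi<\lambda}$ be a chain of essential $\fD$-algebras of density less than $\lambda$. Suppose that each $\fB_\xi\subset\fB_{\xi+1}$ is sealed. Then $\fB=\bigcup_{\xi<\lambda}\fB_\xi$ is an essential $\fD$-algebra and $\multialg{\fB}=\fB+\fD$. In particular, $\corona{\fB}\cong\fD$.
\end{theorem}
\begin{proof}
The union is complete, since any countable subset lies in a single $\fB_\xi$. By Lemma \ref{l:basic}, $\fB$ is essential and there are conditional expectations $\Phi_\xi\colon\fB\to\fB_\xi$. Moreover, each inclusion $\fB_\xi\subset\fB$ is sealed.

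Let $m\in\multialg{\fB}$ and put
\[
C=\{\delta<\lambda: m\fB_\delta\subset\fB_\delta\text{ and }\fB_\delta m\subset\fB_\delta\}.
\]
Since $\lambda$ is regular and exceeds the density of $\fB_\xi$, for every $\xi$ there is an $\eta>\xi$ with $m\fB_\xi\cup\fB_\xi m\subset\fB_\eta$. Iterating this countably many times and taking the supremum shows that $C$ is unbounded in $\lambda$. By continuity of the chain, $C$ contains the supremum of each increasing sequence in $C$.

For $\delta\in C$, Proposition \ref{p:sealed} gives unique $b_\delta\in\fB_\delta$ and $d_\delta\in\fD$ such that $mx=(b_\delta+d_\delta)x$ for all $x\in\fB_\delta$. Let $\delta<\delta'$ be in $C$. For $x\in\fB_\delta$ we have
\[
mx=\Phi_\delta(mx)=\Phi_\delta\big((b_{\delta'}+d_{\delta'})x\big)=(\Phi_\delta(b_{\delta'})+d_{\delta'})x.
\]
By uniqueness, $d:=d_\delta$ is independent of $\delta$, and $b_\delta=\Phi_\delta(b_{\delta'})$.

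We claim that the net $(b_\delta)_{\delta\in C}$ is Cauchy. If not, there are $\varepsilon>0$ and $\delta_1<\delta_2<\cdots$ in $C$ with $\|b_{\delta_{n+1}}-b_{\delta_n}\|\geq\varepsilon$ for all $n$. Let $\delta=\sup_n\delta_n\in C$. The element $b_\delta$ lies in the closure of $\bigcup_n\fB_{\delta_n}$, and $\Phi_{\delta_n}$ is a contraction which fixes $\fB_{\delta_n}$. Hence $b_{\delta_n}=\Phi_{\delta_n}(b_\delta)\to b_\delta$, a contradiction.

Let $b=\lim_\delta b_\delta$. Any $x\in\fB$ belongs to $\fB_\delta$ for all large $\delta\in C$, so $mx=(b+d)x$. Thus $m=b+d$.
\end{proof}

\section{Answering the question}

It remains to build chains of sealed inclusions inside a good class of algebras. We treat the purely infinite case first, as it is the easier one. In the next two lemmas, $\kappa$ is an infinite cardinal which is at least the density of $\fD$.

\begin{lemma}\label{l:sealnuclear}
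Every nuclear, essential $\fD$-algebra $\fB$ of density at most $\kappa$ has a sealed inclusion in a nuclear $\fD$-algebra of density at most $\kappa$.
\end{lemma}
\begin{proof}
Let $S$ be the state space of $\fB+\fD$. The map $a\mapsto\hat a$ into $C(S)$ is unital and completely positive. The KSGNS construction \cite[Chapter 5]{Lance} gives a Hilbert $C(S)$-module $X$, a unital $\ast$-homomorphism $\sigma\colon\fB+\fD\to\mathcal L(X)$, and a vector $\zeta\in X$ such that $\langle\zeta,\sigma(a)\zeta\rangle=\hat a$ and $\sigma(\fB+\fD)\zeta\,C(S)$ spans a dense subspace. Put
\[
\fC=\{(b,z)\in\fB\oplus\mathcal L(X): z-\sigma(b)\in\mathcal K(X)\},
\]
and let $d\in\fD$ act by $(\rho(d),\sigma(d))$. We identify $b\in\fB$ with $(b,\sigma(b))$. The two actions agree on $\fB$, and $(b,z)\mapsto(b,\sigma(b))$ is a conditional expectation.

Since $\langle\zeta,\zeta\rangle=1$, the rank one operator $\theta_{\zeta,\zeta}$ is a projection. The projection $t=(0,\theta_{\zeta,\zeta})$ and the map $\Psi(b,z)=\langle\zeta,z\zeta\rangle$ show that the inclusion is sealed.

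The algebra $\fC$ is an extension of $\fB$ by $\mathcal K(X)$, which is Morita equivalent to $C(S)$. So $\fC$ is nuclear. The functions $\hat a$ generate $C(S)$, so $C(S)$, $X$ and $\fC$ all have density at most $\kappa$.
\end{proof}

The next construction is the one used in \cite{Kumjian}.

\begin{lemma}\label{l:toeplitz}
Every nuclear $\fD$-algebra $\fB$ of density at most $\kappa$ has an admissible inclusion in a nuclear $\fD$-algebra $\fC$ of density at most $\kappa$ with the following property: for all positive $a,b\in\fB$ with $a\neq0$, there is an $x\in\fC$ such that $x^\ast ax=b$.
\end{lemma}
\begin{proof}
Let $\pi$ be a faithful, non-degenerate representation of $\fB$ on a Hilbert space $H$ of dimension at most $\kappa$. Give the Hilbert $\fB$-module $H\otimes\fB$ the left action $\pi\otimes1$. Let $\fC$ be its Toeplitz--Pimsner algebra, which is generated on the Fock module by $\fB$ and the creation operators $T_\eta$ for $\eta\in H\otimes\fB$. It has density at most $\kappa$, and it is nuclear since $\fB$ is \cite[Theorem 4.6.25]{BO}.

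Compression to the zeroth summand of the Fock module is a conditional expectation onto $\fB$. An approximate unit for $\fB$ is one for $\fC$, because $\pi$ is non-degenerate. Hence $\multialg{\fB}\subset\multialg{\fC}$ unitally, and this gives the action of $\fD$.

Given $a$ and $b$, choose $h\in H$ with $\langle h,\pi(a)h\rangle=1$. Then $x=T_{h\otimes b^{1/2}}$ satisfies $x^\ast ax=b$.
\end{proof}

\begin{theorem}\label{t:nuclear}
Let $\fD$ be a unital $C^\ast$-algebra of density at most $\kappa$, where $\kappa$ is infinite. There is a simple, nuclear, purely infinite $C^\ast$-algebra $\fB$ of density at most $\kappa^+$ such that $\corona{\fB}\cong\fD$, and such that the quotient map $\multialg{\fB}\to\corona{\fB}$ has a unital splitting.

If $\fD$ is separable, then $\fB$ can be taken to be the union of an increasing family of $\aleph_1$ copies of $\mathcal O_2\otimes\K$.
\end{theorem}
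\begin{proof}
Represent $\fD$ unitally and faithfully, with infinite multiplicity, on a Hilbert space $H$ of dimension $\kappa$. Then $\fB_0=\mathcal K(H)$ is an essential $\fD$-algebra.

We construct a chain of length $\kappa^+$. Given $\fB_\xi$, let $\fB_\xi\subset\fC$ be provided by Lemma \ref{l:sealnuclear}, let $\fC\subset\fC'$ be provided by Lemma \ref{l:toeplitz}, and put $\fB_{\xi+1}=\fC'\otimes\mathcal O_2$. With the action $\rho\otimes1$ and a slice map, the inclusion $\fC'\subset\fB_{\xi+1}$ is admissible. Hence $\fB_\xi\subset\fB_{\xi+1}$ is sealed. At limit ordinals we take inductive limits. All terms are nuclear and of density at most $\kappa$, and they are essential by Lemma \ref{l:basic}.

The union $\fB$ is nuclear, and $\multialg{\fB}=\fB+\fD$ by Theorem \ref{t:chain}. Any two positive elements $a\neq0$ and $b$ of $\fB$ lie in a common $\fB_\xi$, so $b=x^\ast ax$ for some $x\in\fB$. Thus $\fB$ is simple and purely infinite.

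Suppose that $\kappa=\aleph_0$, and let $\delta<\omega_1$ be a limit ordinal. A non-zero ideal of $\fB_\delta$ meets some $\fB_\xi$ with $\xi<\delta$, and then it contains $\fB_\eta$ for all $\eta<\delta$. So $\fB_\delta$ is simple. It is also separable, nuclear and non-unital. It is $\mathcal O_2$-stable, being a sequential limit of $\mathcal O_2$-stable algebras \cite[Corollary 3.4]{TW}. By Zhang's dichotomy and Kirchberg's $\mathcal O_2$-absorption theorem, see \cite[Proposition 4.1.3 and Theorem 7.1.2]{Rordam-book}, we get $\fB_\delta\cong\mathcal O_2\otimes\K$.
\end{proof}

We now turn to AF algebras, and assume for the rest of this section that $\fD$ is separable. Lemma \ref{l:sealnuclear} has two defects here. The space $S$ is connected, and a projection in $\fB$ may dominate infinitely many orthogonal, equivalent projections in $\mathcal K(X)$, so that $\fC$ embeds in no simple AF algebra. We remove the first defect by Milutin's lemma and the second by excision.

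\begin{lemma}\label{l:excision}
Let $\fB$ be an essential $\fD$-algebra which is separable, simple, non-elementary and AF. For every state $\varphi$ on $\fE=\fB+\fD$, every finite set $F\subset\fE$ and every $\varepsilon>0$, there is a non-zero projection $p\in\fB$ with $\|pap-\varphi(a)p\|<\varepsilon$ for all $a\in F$.
\end{lemma}
\begin{proof}
An irreducible representation of $\fB$ extends to a faithful, irreducible representation of $\fE$, since $\fB$ is a simple, essential ideal. Its image contains no non-zero compact operator, for otherwise the compacts would meet $\fB$, and $\fB$ would be elementary. By Glimm's lemma \cite[Lemma 1.4.11]{BO}, the pure states of $\fE$ are dense in its state space. So we may assume that $\varphi$ is pure.

By excision \cite[Proposition 2.2]{AAP}, there is a positive $z\in\fE$ of norm one with $\|z(a-\varphi(a))z\|<\varepsilon/2$ for $a\in F$. Let $0<\eta<1$ and $y=(z-(1-\eta))_+$. Since $\fB$ is essential in $\fE$, the hereditary subalgebra $\overline{y\fB y}$ is non-zero, and therefore it contains a non-zero projection $p$. Then $\|p-zp\|\leq\eta$, so
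\[
\|p(a-\varphi(a))p\|<\varepsilon/2+2\eta\|a-\varphi(a)\|\qquad\text{for }a\in F.
\]
It suffices to take $\eta$ small.
\end{proof}

\begin{lemma}\label{l:sealAF}
Let $\fB$ be as in Lemma \ref{l:excision}. There is a sealed inclusion of $\fB$ in a separable AF $\fD$-algebra $\fC$ such that $\fC$ has a full projection, and such that there are surjective $\ast$-homomorphisms $\pi_n\colon\fC\to\fB$, for $n\in\mathbb N$, with $\bigcap_n\ker\pi_n=0$.
\end{lemma}
\begin{proof}
Let $\fE=\fB+\fD$. Its state space $S$ is compact and metrisable. By Milutin's lemma \cite[Theorem 5.6]{Pelczynski}, there are a continuous surjection $r$ from the Cantor set $Y$ onto $S$, and a unital, positive map $u\colon C(Y)\to C(S)$ with $u(f\circ r)=f$ for all $f\in C(S)$.

Choose a sequence $(y_n)$ in $Y$ all of whose tails are dense. Since $\fE$ is separable, Lemma \ref{l:excision} gives non-zero projections $p_n\in\fB$ such that
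\[
\|p_nap_n-\hat a(r(y_n))\,p_n\|\longrightarrow0\qquad\text{for all }a\in\fE.
\]
We work in $\ell^\infty(\mathbb N,\fB)$. The algebra $\fE$ acts on it coordinatewise, and $\fB$ sits in it as the constant sequences. Write $c_0=c_0(\mathbb N,\fB)$. For $f\in C(Y)$ put $t_f=(f(y_n)p_n)_n$, and let $t=t_1$. Then $f\mapsto t_f$ is a $\ast$-homomorphism, which is isometric modulo $c_0$ because the tails of $(y_n)$ are dense. Moreover,
\begin{equation}\label{eq:compress}
t_f\,a\,t_g-t_{f\cdot(\hat a\circ r)\cdot g}\in c_0\qquad\text{for }f,g\in C(Y),\ a\in\fE.
\end{equation}

Let $\fC_1$ be the closed linear span of $c_0$ and the elements $at_fa'$, for $a,a'\in\fE$ and $f\in C(Y)$. By \eqref{eq:compress} it is a $C^\ast$-algebra, and it is invariant under multiplication by $\fE$. Thus $\fC=\fC_1+\fB$ is a separable $\fD$-algebra which contains $\fC_1$ as an ideal. Let $\pi_n$ be evaluation at $n$. These maps are surjective and jointly faithful. Sending $x\in\fC$ to the constant sequence $\pi_1(x)$ is a conditional expectation onto $\fB$.

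By \eqref{eq:compress}, each $x\in t\fC t$ equals $t_f$ modulo $c_0$ for a unique $f\in C(Y)$, and $x\mapsto f$ is a unital $\ast$-homomorphism. Put $\Psi(x)=u(f)$. Then $\Psi(tat)=u(\hat a\circ r)=\hat a$ for $a\in\fE$, so the inclusion is sealed.

The image of $t$ in $\fC_1/c_0$ is a full projection with corner $C(Y)$. So $\fC_1/c_0$ is a separable algebra Morita equivalent to an AF algebra, and is therefore AF. The ideal $c_0$ is AF, and so is $\fC/\fC_1$, which is a quotient of $\fB$. Extensions of separable AF algebras are AF \cite{Brown}, so $\fC$ is AF.

Finally, let $e\in\fB$ be a non-zero projection. Then $e$ and $t$ together generate $\fC$ as an ideal. As $\fC$ has an approximate unit of projections, some projection $q\in\fC$ satisfies $\|qe-e\|<1$ and $\|qt-t\|<1$. Both $e$ and $t$ are subequivalent to $q$, so $q$ is full.
\end{proof}

The maps $\pi_n$ now serve as point evaluations, as in \cite{Goodearl}.

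\begin{lemma}\label{l:goodearl}
The algebra $\fC$ of Lemma \ref{l:sealAF} has an admissible inclusion in a separable, simple AF $\fD$-algebra.
\end{lemma}
\begin{proof}
Let $(n(k))_{k\geq0}$ be a sequence in $\mathbb N$ taking every value infinitely often. We construct $\fD$-algebras $\fC_k=\fC\otimes\fL_k$ with actions $\rho_k$, where each $\fL_k$ is a separable, simple AF algebra. Start with $\fL_0=\mathbb C$ and the given action.

Given $\fC_k$, let $\fN_k=\fB\otimes\fL_k$, which is simple, and let $\theta_k=\pi_{n(k)}\otimes\id\colon\fC_k\to\fN_k$. This map is surjective, so it extends unitally to the multiplier algebras. Choose a full projection $q_k\in\fC_k$ and a non-zero projection $e_k\in\fN_k$. Put $\fL_{k+1}=M_2(\fL_k\otimes\fN_k)$, so that $\fC_{k+1}=M_2(\fC_k\otimes\fN_k)$. Define
\[
\iota_k(x)=\begin{pmatrix}x\otimes e_k&0\\0&q_k\otimes\theta_k(x)\end{pmatrix},\qquad
\rho_{k+1}(d)=\begin{pmatrix}\rho_k(d)\otimes1&0\\0&1\otimes\theta_k(\rho_k(d))\end{pmatrix}.
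\]
Then $\iota_k\colon\fC_k\to\fC_{k+1}$ is an embedding with $\rho_{k+1}(d)\iota_k(x)=\iota_k(\rho_k(d)x)$. If $\omega$ is a state on $\fN_k$ with $\omega(e_k)=1$, then $(z_{ij})\mapsto(\id\otimes\omega)(z_{11})$ is a contractive, completely positive left inverse of $\iota_k$. So $\iota_k$ is admissible. By Lemma \ref{l:basic}, $\fC$ has an admissible inclusion in the separable AF algebra $\fC_\infty=\varinjlim\fC_k$.

To see that $\fC_\infty$ is simple, take a non-zero ideal. It contains a non-zero $x\in\fC_k$ for some $k$. The maps $\pi_n\otimes\id$ are jointly faithful, so $(\pi_n\otimes\id)(x)\neq0$ for some $n$. Looking at the upper left corner, we see that the image $x_j$ of $x$ in $\fC_j$ has the same property for every $j\geq k$. Hence $\theta_j(x_j)\neq0$ whenever $j\geq k$ and $n(j)=n$. For such $j$, the element $q_j\otimes\theta_j(x_j)$ is full in $\fC_j\otimes\fN_j$, so $x_{j+1}$ is full in $\fC_{j+1}$. As there are infinitely many such $j$, the ideal is all of $\fC_\infty$.
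\end{proof}

\begin{theorem}\label{t:AF}
Let $\fD$ be a separable, unital $C^\ast$-algebra. There is a simple AF algebra $\fB$ of density $\aleph_1$ such that $\corona{\fB}\cong\fD$, and such that the quotient map $\multialg{\fB}\to\corona{\fB}$ has a unital splitting.
\end{theorem}
\begin{proof}
Let $\fB_0=M_{2^\infty}\otimes\K$, with $\fD$ acting on the second factor by a unital, faithful representation of infinite multiplicity. This is an essential $\fD$-algebra.

We construct a chain of length $\omega_1$ of separable, simple AF $\fD$-algebras. Each term will be essential by Lemma \ref{l:basic}, and non-elementary because it contains $\fB_0$. Given $\fB_\xi$, Lemmas \ref{l:sealAF} and \ref{l:goodearl} provide a sealed inclusion $\fB_\xi\subset\fB_{\xi+1}$. At countable limit ordinals, the inductive limit is again separable, simple and AF.

By Theorem \ref{t:chain}, the union $\fB$ satisfies $\multialg{\fB}=\fB+\fD$. It is simple and of density at most $\aleph_1$. It is not separable, since it is non-unital with a separable corona. Every finite subset of $\fB$ is approximately contained in a finite-dimensional subalgebra. In density $\aleph_1$, this implies that $\fB$ is the inductive limit of a directed family of finite-dimensional subalgebras \cite[Theorem 1.5]{FK}.
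\end{proof}

\section{How this affects extension theory}

In this section $\fB$ is one of the algebras constructed in Theorems \ref{t:nuclear} and \ref{t:AF}, and $(\fB_\xi)$ is the chain used to build it.

For a separable, stable ideal with the corona factorisation property, suitably full extensions of a separable, nuclear algebra are classified by $KK^1$ \cite[Theorem 3.2]{Gabe}. For $\mathcal O_2\otimes\K$ there is just one class. For an increasing union of copies of $\mathcal O_2\otimes\K$, the classification problem can be arbitrary.

\begin{corollary}
Let $\fA$ be any $C^\ast$-algebra. Every extension of $\fA$ by $\fB$ splits. The strong unitary equivalence classes of these extensions are in bijection with the unitary equivalence classes of $\ast$-homomorphisms $\fA\to\fD$.
\end{corollary}
\begin{proof}
Busby maps are $\ast$-homomorphisms into $\corona{\fB}\cong\fD$. The unital splitting $\fD\to\multialg{\fB}$ lifts all of them, and it lifts all unitaries of $\fD$.
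\end{proof}

\begin{remark}
Sakai's question arose from his theorem that every derivation of a simple $C^\ast$-algebra is implemented by a multiplier \cite{Sakai2}. The centre of $\multialg{\fB}$ is $\mathbb C1$. So the Lie algebra of derivations of $\fB$, modulo those implemented by elements of $\fB$, is $\fD/\mathbb C1$. Taking $\fD=\mathbb C$ in Theorem \ref{t:AF} gives a non-unital, simple AF algebra all of whose derivations are inner.
\end{remark}

Absorption theorems concern stable ideals, so we also compute the multipliers of the stabilisation.

\begin{proposition}\label{p:stable}
We have $\multialg{\fB\otimes\K}=\multialg{\multialg{\fB}\otimes\K}$. Consequently there are unital $\ast$-homomorphisms
\[
\multialg{\fD\otimes\K}\xrightarrow{\ \nu\ }\multialg{\fB\otimes\K}\xrightarrow{\ \mu\ }\multialg{\fD\otimes\K}
\]
such that $\mu\circ\nu=\id$ and $\mu(\fB\otimes\K)=0$.
\end{proposition}
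\begin{proof}
Let $\fE=\multialg{\fB}=\fB+\fD$. Since $\fB\otimes\K$ is an essential ideal in $\fE\otimes\K$, we have $\multialg{\fE\otimes\K}\subset\multialg{\fB\otimes\K}$. Conversely, let $m\in\multialg{\fB\otimes\K}$. Its matrix entries lie in $\fE$.

Fix $j$, put $P_n=1\otimes(e_{11}+\dots+e_{nn})$, and let $c_n\in\fE$ be the $(j,j)$ entry of $m^\ast(1-P_n)m$. Each $c_n$ is positive, and $b^\ast c_nb\to0$ for every $b\in\fB$. There is a $\xi$ such that all the $c_n$ lie in $\fB_\xi+\fD$. Let $t$ and $\Psi$ witness that $\fB_\xi\subset\fB$ is sealed. Then
\[
\|(1-P_n)m(1\otimes e_{jj})\|^2=\|c_n\|=\|\hat c_n\|=\|\Psi(tc_nt)\|\leq\|tc_nt\|\longrightarrow0.
\]
So $m(1\otimes e_{jj})\in\fE\otimes\K$ for all $j$. The same holds for $m^\ast$, and hence $m$ is a multiplier of $\fE\otimes\K$. The maps $\nu$ and $\mu$ are induced by the unital $\ast$-homomorphisms $\fD\to\fE\to\fD$.
\end{proof}

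We end with the counter example announced in the introduction. As usual, $\oplus$ denotes a Cuntz sum, and an extension is \emph{nuclearly absorbing} if it is strongly unitarily equivalent to its sum with any trivial, weakly nuclear extension.

\begin{example}
Let $Z=\prod_{n=1}^\infty S^2$ and $\fD=C(Z)$. By R{\o}rdam \cite[Proposition 4.5]{Rordam}, there is a projection $Q\in\multialg{\fD\otimes\K}$ which is not properly infinite, although $Q\oplus Q\sim1$. Let $\fB$ be the simple AF algebra given by Theorem \ref{t:AF}, and put $P=\nu(Q\oplus0)\in\multialg{\fB\otimes\K}$.

\textbf{The algebra $\fB\otimes\K$ does not have the corona factorisation property.} We have $P\oplus P\sim1$, so $P$ is full. It is not properly infinite, since $\mu(P)\sim Q$ is not. Thus $\sigma$-unitality cannot be removed from \cite[Corollary 1]{Robert}, even in nuclear dimension zero.

Now consider the trivial extension $\mathfrak e$ of $\mathbb C$ by $\fB\otimes\K$ with splitting $1\mapsto P$. Both $P$ and $1-P$ are full, so the unitisation of $\mathfrak e$ is full. Also, $\mathfrak e$ absorbs the zero extension, since $Q\oplus0$ and $(Q\oplus0)\oplus0$ are unitarily equivalent.

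\textbf{The extension $\mathfrak e$ and its unitisation are purely large.} Let $x=b+\alpha P+\beta(1-P)$, where $b\in\fB\otimes\K$ and $(\alpha,\beta)\neq(0,0)$. Choose $\xi$ with $b\in\fB_\xi\otimes\K$. The projection $P$ leaves $\fB_\xi\otimes\K$ invariant. It acts there as the image of $Q\oplus0$ under the unital map $\multialg{\fD\otimes\K}\to\multialg{\fB_\xi\otimes\K}$. So $P$ and $1-P$ define a full extension of $\mathbb C\oplus\mathbb C$ by the separable, stable AF algebra $\fB_\xi\otimes\K$. This extension is purely large by \cite{Robert} and \cite{KN}. Hence $\overline{x(\fB_\xi\otimes\K)x^\ast}$ contains a non-zero, $\sigma$-unital, stable $C^\ast$-subalgebra. That subalgebra lies in $\overline{x(\fB\otimes\K)x^\ast}$, and it is full in $\fB\otimes\K$ by simplicity.

\textbf{The extension $\mathfrak e$ is not nuclearly absorbing.} Otherwise it would absorb the trivial extension with splitting $1\mapsto1$. There would then be a unitary $U\in\multialg{\fB\otimes\K}$ with $U^\ast PU-P\oplus1\in\fB\otimes\K$. Applying $\mu$ gives $Q\sim Q\oplus1$. But then $Q\oplus Q\sim1\precsim Q$, so $Q$ would be properly infinite.

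Thus the corrected Elliott--Kucerovsky theorem \cite[Corollary 2.4]{Gabe}, which holds for all $\sigma$-unital, stable ideals, fails for a stable, simple AF ideal of density $\aleph_1$.
\end{example}

\end{document}
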